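\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}

\title{The exact order of smoothed Pareto sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\I}{\mathbb I}
\newcommand{\A}{\mathcal A}
\newcommand{\one}{\vec 1}
\newcommand{\eps}{\varepsilon}

\newtheorem{prop}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{remark}{Remark}
\newtheorem{cor}{Corollary}

\begin{document}

\maketitle

\begin{abstract}
This paper determines the order of the smoothed number of Pareto optima in binary optimization. Take $n$ variables, one arbitrary objective, and $d\ge2$ linear objectives whose coefficients have quasiconcave densities bounded by $\phi$. We prove that, for every feasible set, the expected number of Pareto optima is $O((n^2\phi/\log n)^d)$. Hence the order $n^{2d}$ in the bound of Moitra and O'Donnell, which is attained for $d=1$, is attained for no $d\ge2$. The proof foliates the objective space by lines, on which domination becomes a scalar comparison. A matching construction shows that the new bound is optimal, including the power of the logarithm.
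\end{abstract}

\section*{Introduction}

Many algorithms for problems with several objectives work by listing the Pareto optima. There can be exponentially many of them, but in practice there are usually few. Beier and V\"ocking \cite{BV04} explained this by means of smoothed analysis \cite{ST04}. In the general form of their model, an adversary chooses a feasible set in $\{0,1\}^n$ and one objective. The coefficients of $d$ further, linear, objectives are then drawn independently from densities bounded by $\phi$. The largest expected number of Pareto optima that the adversary can obtain is called their \emph{smoothed number} (cf. the survey \cite{Ro20}).

For $d=1$ the smoothed number is $O(n^2\phi)$ \cite{BRV07}, and the order $n^2$ is attained \cite{BV04}. For general $d$, R\"oglin and Teng \cite{RT09} found the first polynomial bound. Moitra and O'Donnell \cite{MO11} improved it to $O(n^{2d}\phi^{d(d+1)/2})$, and Brunsch and R\"oglin \cite{BR15} obtained $O(n^{2d}\phi^d)$ for quasiconcave densities. The question of lower bounds, raised in \cite{RT09,MO11}, led to the estimates $\Omega(n^d)$ and $\Omega(n^{d-1.5}\phi^d)$ \cite{GR11,BGRR14}. The true order for $d\ge2$ was left open (cf. the discussion closing \cite{GR11}).

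The main result of this paper is the upper bound $O((n^2\phi/\log n)^d)$, valid for all $d\ge2$, all feasible sets and all choices of the arbitrary objective (Theorem \ref{upper}). It holds for quasiconcave densities, and for arbitrary densities when $\phi$ is fixed. We also give instances that attain it (Theorem \ref{lower}), so that the order is settled in both cases (Corollary \ref{order}). When all the objectives are perturbed, the logarithmic gain appears already for two criteria. This improves the smoothed running time of the Nemhauser--Ullmann algorithm (Corollary \ref{knapsack}).

Our starting point is an idea of Cerri, Frosini and Landi \cite{CFL06} in Size Theory. They restrict the order of $\R^d$ to lines with positive direction, along which the sublevel sets of a vector function are those of one scalar maximum, and then argue in one dimension. (In optimization this maximum is known as the Pascoletti--Serafini scalarization \cite{PS84}.) We apply the reduction to the random vector that multiplies a single variable. As this vector runs along a leaf, the solutions containing the variable leave the Pareto front one after the other, in a fixed order. This ordering lets us show that solutions with very close objective values seldom differ in fewer than $c\log n$ variables (Propositions \ref{sparse} and \ref{separation}). Each of these variables must then be nearly undecided, which is unlikely.

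Other ingredients have earlier sources. Redrawing the coefficients of one variable is the method of the isolation lemma \cite{MVV87} and of \cite{BV06,BRV07}. The lower bound starts from the vertices of a zonotope, as in \cite{GR11}. It modifies them on variables of small reduced cost, as in \cite{DF89}, and it obtains the factor $\phi^d$ by cloning, as in \cite{BR11,BGRR14}.\\
\textbf{Outline.} Section \ref{Definitions} describes the model, and Section \ref{Reduction} contains the reduction to the leaves. The upper bound is proved in Section \ref{Upper} and the lower bound in Section \ref{Lower}. The example in Section \ref{Example} shows that two fully perturbed objectives are needed for the gain. Section \ref{Links} deals with the knapsack problem, and Section \ref{Conclusions} lists what remains open.

\section{Definition of smooth instance}\label{Definitions}

Throughout, $n\ge2$, $\phi\ge1$, and logarithms are in base $2$. The letters $C,c$ denote positive constants that depend only on $d$ and may change from line to line. We write $q\preceq q'$ if $q_j\le q'_j$ for all $j$. The vector $(1,\dots,1)$ is denoted by $\one$, and $\I(\cdot)$ is the indicator of a condition.

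\begin{definition}
A \emph{$\phi$-smooth instance with $d$ perturbed objectives} consists of a non-empty set $S\subseteq\{0,1\}^n$, a fixed function $V^0:S\to\R$, and a random map
$$V(x)=\sum_{i=1}^n x_iv_i\in\R^d.$$
The $dn$ entries of the \emph{columns} $v_1,\dots,v_n$ are independent, lie in $[-1,1]$, and have densities bounded by $\phi$. The instance is \emph{pure} if $V^0$ is constant. It is \emph{quasiconcave} if each density is nondecreasing up to some point and nonincreasing after it.
\end{definition}

\begin{definition}
We call $y$ a \emph{rival} of $x$ if $y\ne x$ and $V^0(y)\le V^0(x)$. For $T\subseteq S$, the \emph{Pareto set} $P(T)$ consists of the $x\in T$ having no rival $y\in T$ with $V(y)\preceq V(x)$.
\end{definition}

Almost surely $V$ is injective, and then this is the usual Pareto set for the minimization of $(V^0,V)$. The shape of the densities will enter only through the number
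$$
\omega=\max_f\ \frac1\phi\sum_{j\in\mathbb Z}\ \sup\left\{f(s):\frac j\phi\le s<\frac{j+1}\phi\right\}\ \ge1,
$$
where $f$ varies among the $dn$ densities.

\begin{remark}\label{omega}
We always have $\omega\le2\phi+2$. For quasiconcave instances $\omega\le4$. Indeed, the interval containing a mode and its two neighbours contribute at most $3$. Every other interval contributes at most the integral of $f$ over the next interval towards the mode.
\end{remark}

\section{Reduction to the leaves}\label{Reduction}

In this section and the next we multiply all the columns by $\phi$. Pareto sets do not change, the entries lie in $[-\phi,\phi]$, and their densities are at most $1$.

We foliate $\R^d$ by the lines parallel to $\one$. For a finite set $Y\subseteq\R^d$ and $b\in\R^d$ we put
$$
h_Y(b)=\min_{q\in Y}\ \max_{j=1,\dots,d}(q_j-b_j),
$$
with $h_\emptyset=+\infty$. As in \cite{CFL06}, some $q\in Y$ satisfies $q\preceq b+s\one$ if and only if $h_Y(b)\le s$. The function $h_Y$ is nonincreasing in each coordinate, and
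\begin{equation}\label{leaf}
h_Y(b+s\one)=h_Y(b)-s.
\end{equation}

\begin{lemma}\label{layer}
Let $Y$ be fixed, and let $v$ have independent coordinates with densities at most $1$. Then $\Pr(0<h_Y(v)\le\delta)\le d\delta$.
\end{lemma}
\begin{proof}
Let $G_0=\{h_Y>0\}$ and $G_j=G_{j-1}-\delta e_j$, where $e_1,\dots,e_d$ is the standard basis. These are decreasing sets of $\R^d$, and by \eqref{leaf} the event is $v\in G_0\setminus G_d$. The set $G_{j-1}\setminus G_j$ meets each line parallel to $e_j$ in an interval of length at most $\delta$. Hence it has probability at most $\delta$.
\end{proof}

\begin{definition}
For $r>0$, a point $q\in Y$ is \emph{$r$-exposed in $Y$} if $h_Y(q)>-r$, that is, if no $q'\in Y$ satisfies $q'\preceq q-r\one$.
\end{definition}

This property is preserved when $Y$ is translated and when other points are removed.

\begin{lemma}\label{packing}
The $r$-exposed points of $Y$ that lie in an axis-parallel cube of side $\ell$ can be covered by $2d(\ell/r+1)^{d-1}$ cubes of side $r$.
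\end{lemma}
\begin{proof}
Cover the cube by a grid of $J^d$ half-open cubes of side $r$, with $J\le\ell/r+1$. The grid splits into at most $dJ^{d-1}$ diagonals in the direction $\one$. If two cubes of a diagonal are at least two steps apart and the lower one meets $Y$, then the upper one contains no $r$-exposed point. So at most two cubes of each diagonal are needed.
\end{proof}

We shall average over Pareto optima. Set $N=\max_{T\subseteq S}\E|P(T)|$ and, for a function $\Phi(x,v_1,\dots,v_n)\ge0$,
$$
\langle\Phi\rangle_T=\frac1N\,\E\sum_{x\in P(T)}\Phi(x,v_1,\dots,v_n).
$$
Thus $\langle1\rangle_T\le1$. The next lemma allows us to redraw one column inside such an average. A \emph{cell} is a half-open unit cube of the integer grid, and $\E_i$ denotes the expectation over $v_i$ alone.

\begin{lemma}\label{redraw}
For every $i$ and $T$ we have $\langle\Phi\rangle_T\le2\max_{T'}\langle\E_i\Phi\rangle_{T'}$. Moreover, if $\int_w\Phi\,dv_i\le\Psi_w$ for every cell $w$, then
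$$\langle\Phi\rangle_T\le2\omega^d\sup_{w,T'}\langle\Psi_w\rangle_{T'}.$$
\end{lemma}
\begin{proof}
Let $T_a=\{x\in T:x_i=a\}$. Then $P(T)\subseteq P(T_0)\cup P(T_1)$. The sets $P(T_a)$ do not depend on $v_i$, since changing $v_i$ only translates $V(T_a)$. Hence $\langle\Phi\rangle_T\le\langle\E_i\Phi\rangle_{T_0}+\langle\E_i\Phi\rangle_{T_1}$. If $\alpha_w$ is the supremum on $w$ of the density of $v_i$, then $\E_i\Phi\le\sum_w\alpha_w\Psi_w$ and $\sum_w\alpha_w\le\omega^d$.
\end{proof}

\section{Upper bounds for the number of Pareto optima}\label{Upper}

In this section $d\ge2$. For $A\subseteq\{1,\dots,n\}$, let $x^A$ be obtained from $x$ by switching the variables in $A$. We put
$$
\tilde v_i=(1-2x_i)v_i,\qquad V_x(A)=\sum_{i\in A}\tilde v_i=V(x^A)-V(x).
$$
We also fix the notation
$$
\gamma=\frac1{40},\qquad r_k=\frac kn\,n^{\gamma/k},\qquad \kappa=\max\left\{1,\frac{\log n}{\log(2\omega)}\right\}.
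$$
A member $A$ of a family $\A$ is called $r$-exposed in $\A$ when $V_x(A)$ is $r$-exposed in $V_x(\A)$.

\begin{definition}
A \emph{$k$-probe} assigns to each $x\in S$ a family $\A_x$ of subsets of $\{1,\dots,n\}$ of size at most $k$, and a translate $W_x$ of $[0,1]^d$. Neither depends on the columns. The \emph{count} $m$ of the probe at $x$ is the number of sets $A\in\A_x$ that are $r_k$-exposed in $\A_x$ and satisfy $V_x(A)\in W_x$.
\end{definition}

By Lemma \ref{packing}, the values of the counted sets occupy about $r_k^{-(d-1)}$ cubes of side $r_k$ at most. The following result is the main step of the paper. It says that, for small $k$, the count itself is on average no larger.

\begin{prop}\label{sparse}
There is $c_0=c_0(d)\in(0,\gamma/d]$ such that, if $1\le k\le c_0\log n/\log(2\omega)$, the count of every $k$-probe satisfies
$$\langle m\rangle_T\le C\,r_k^{-(d-1)}\qquad\text{for all }T\subseteq S.$$
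\end{prop}
\begin{proof}
The hypothesis implies $n\ge2^{1/c_0}$, so for small $c_0$ we have $r:=r_k\le1$. ``Exposed'' will mean $r$-exposed. Let
$$M=\sup\ \lambda^2\langle\I(m>\lambda)\rangle_T,$$
the supremum being over all $\lambda>0$, all $T$ and all $k$-probes. It is finite because $m\le2^n$. Put $\lambda_0=4d(1/r+1)^{d-1}$. We shall prove that
\begin{equation}\label{goal}
\lambda^2\langle\I(m>\lambda)\rangle_T\le M/2\qquad\text{whenever }\lambda\ge\lambda_0.
\end{equation}
Then $M\le\max\{\lambda_0^2,M/2\}$, so $M\le\lambda_0^2$. Integration in $\lambda$ gives $\langle m\rangle_T\le2\lambda_0$, which is the claim.

Fix a probe and $\lambda\ge\lambda_0$. We drop the subscript $x$ from $\A_x$, $W_x$, $V_x$, and write $W^+=W+[-1,1]^d$.

\medskip\noindent\emph{Step 1: quantities that do not depend on $v_i$.}
Given $i$, split $\A$ into the family $\A^1$ of the sets containing $i$ and the family $\A^0$ of the others. For a cell $w$, let $\tilde w$ be the closure of $(1-2x_i)w$. Let $\mathcal E_{i,w}$ consist of
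\begin{itemize}
\item the sets $A$ exposed in $\A^0$ with $V(A)\in W^+$, and
\item the sets $A$ exposed in $\A^1$ with $V(A\setminus\{i\})\in W^+-\tilde w$.
\end{itemize}
This family and its size $m_{i,w}$ do not depend on $v_i$. If $v_i\in w$, it contains every set that is exposed in $\A$ and has its value in $W^+$. In particular, $m\le m_{i,w}$ in that case.

The cubes $W^+$ and $W^+-\tilde w$ have sides $3$ and $4$. Hence $m_{i,w}$ is at most a sum of $\nu=3^d+4^d$ counts of $k$-probes, built on the families $\A^0$ and $\{A\setminus\{i\}:A\in\A^1\}$. It follows that $\langle\I(m_{i,w}>s)\rangle_{T'}\le\nu^3M/s^2$ for all $s>0$ and all $T'$. Integrating this tail, we obtain
\begin{equation}\label{tail}
\langle\Psi_{i,w}\rangle_{T'}\le\frac{4\nu^3M}\lambda,\qquad\text{where }\Psi_{i,w}=\lambda^{-1/2}\,m_{i,w}^{3/2}\,\I(m_{i,w}>\lambda).
\end{equation}

\medskip\noindent\emph{Step 2: close pairs.}
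Suppose that $m>\lambda$. By Lemma \ref{packing}, the values of the counted sets lie in at most $\lambda/2$ cubes of side $r$. Pairing the sets inside each cube, we find at least $\lambda/4$ disjoint pairs $\{A,A'\}$ of counted sets with $\|V(A)-V(A')\|_\infty\le r$.

Let $p_i$ be the number of sets that contain $i$, are exposed in $\A$ and have their value in $W^+$. Let $m_i=m_{i,w}$, where $w$ is the cell containing $v_i$. We define the \emph{cost} of a pair to be
$$
\sum_{i\in A\triangle A'}\beta_i,\qquad\text{where }\beta_i=\sqrt{\lambda/p_i}+\sqrt{m_i/\lambda}.
$$
Here $p_i\ge1$ for each $i$ in the sum. We call a pair \emph{cheap} if its cost is at most $L$, where $L\ge2k$ will be chosen in Step 5.

\medskip\noindent\emph{Step 3: the total cost.}
Consider the counted sets $A\in\A^1$ whose value is within distance $r$, in the $\max$-norm, of the value of some set of $\A^0$. Let $X_i$ be $\beta_i$ times their number, and $X_i=0$ if there are none. Since the pairs are disjoint, their total cost is at most $\sum_iX_i$.

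We integrate $X_i$ over $v_i\in w$, keeping $x$ and the other columns fixed. We may assume that $Y=V(\A^0)$ is not empty. Let $\mathcal L\subseteq\mathcal E_{i,w}$ be the list of the sets $A$ exposed in $\A^1$ with $V(A\setminus\{i\})\in W-\tilde w$. For every $v_i\in w$, this list contains all the counted sets of $\A^1$, and all its members have their value in $W^+$.

Write $\tilde v_i=b+s\one$ with $b_d=0$. Then $dv_i=db\,ds$, and the $b$ whose leaf meets $\tilde w$ form a set of measure at most $2^{d-1}$. Fix such a leaf, and put $s_A=r+h_Y(V(A\setminus\{i\})+b)$ for $A\in\mathcal L$. By \eqref{leaf},
$$h_Y(V(A))=s_A-r-s.$$
So $A$ is exposed in $\A$ exactly when $s<s_A$. If it contributes to $X_i$, then also $h_Y(V(A))\le r$, and hence $s\in[s_A-2r,s_A)$.

Number the list so that $s_{A_1}\ge s_{A_2}\ge\cdots$. Whenever $A_j$ is exposed in $\A$, so are $A_1,\dots,A_{j-1}$, and therefore $p_i\ge j$. Thus
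$$
\int_wX_i\,dv_i\le2^{d}r\sum_{j=1}^{m_{i,w}}\left(\sqrt{\lambda/j}+\sqrt{m_{i,w}/\lambda}\right)
\le2^dr\left(2\sqrt{\lambda m_{i,w}}+\lambda^{-1/2}m_{i,w}^{3/2}\right).
$$
Consequently
\begin{equation}\label{costly}
\int_w\I(m_i>\lambda)X_i\,dv_i\le3\cdot2^d\,r\,\Psi_{i,w}.
\end{equation}

\medskip\noindent\emph{Step 4: the cheap pairs.}
Let $\{A,A'\}$ be cheap, $Z=A\triangle A'$ and $t=|Z|$, so that $1\le t\le2k$. Some $i\in Z$ satisfies $m_i\le\lambda(L/t)^2$. Moreover, the inequality between the arithmetic and geometric means gives
$$\prod_{j\in Z}\frac{p_j}\lambda\ge(t/L)^{2t}.$$
Let $p_j^{i,w}$ be the number of members of $\mathcal E_{i,w}$ containing $j$. Then $\sum_jp_j^{i,w}\le km_{i,w}$, and $p_j\le p_j^{i,w}$ if $v_i\in w$. Hence, for the index $i$ just found and the cell $w$ containing $v_i$, the set $Z$ belongs to
$$
\mathcal Z_{i,w}=\bigcup_{t=1}^{2k}\Big\{Z:\ |Z|=t,\ \ m_{i,w}\le\lambda(L/t)^2,\ \ \prod_{j\in Z}\frac{p_j^{i,w}}\lambda\ge(t/L)^{2t}\Big\}.
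$$
This family does not depend on $v_i$, and it is small. Indeed, if it has members of size $t$, their number is at most
$$
\Big(\frac Lt\Big)^{2t}\frac{(km_{i,w}/\lambda)^t}{t!}\le\Big(\frac{ekL^4}{t^5}\Big)^t\le\Big(\frac{eL}t\Big)^{5t}.
$$
The last expression increases with $t$ for $t\le L$. So $|\mathcal Z_{i,w}|\le K:=2k(eL/2k)^{10k}$.

For $v_i\in w$, let $X_i'$ be the number of couples $(A,Z)\in\mathcal E_{i,w}\times\mathcal Z_{i,w}$ with $i\in A\cap Z$ and $\|V(A)-V(A\triangle Z)\|_\infty\le r$. There are at most $\sum_iX_i'$ cheap pairs. For a given couple we have $i\notin A\triangle Z$, so the last condition confines $v_i$ to a cube of side $2r$. Therefore $\int_wX_i'\,dv_i\le(2r)^dKm_{i,w}$, and
\begin{equation}\label{cheap}
\int_w\I(m_i>\lambda)X_i'\,dv_i\le(2r)^dK\,\Psi_{i,w}.
\end{equation}

\medskip\noindent\emph{Step 5: conclusion.}
Since $m\le m_i$ for all $i$, Steps 2--4 give
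$$
\frac\lambda4\,\I(m>\lambda)\le\sum_{i=1}^n\I(m_i>\lambda)\Big(\frac{X_i}L+X_i'\Big).
$$
We apply Lemma \ref{redraw} to each term, using \eqref{tail}, \eqref{costly} and \eqref{cheap}. This yields a constant $C_1=C_1(d)\ge1$ such that
$$
\lambda^2\langle\I(m>\lambda)\rangle_T\le C_1\omega^d\Big(\frac{nr}L+nr^dK\Big)M.
$$
Choose $L=4C_1\omega^dnr=4C_1\omega^dkn^{\gamma/k}\ge2k$. The first summand then contributes $M/4$, and $K=2k(2eC_1\omega^d)^{10k}n^{10\gamma}$. Since $d\ge2$, we have $nr^d\le nr^2\le k^2n^{2\gamma-1}$. Hence
$$
C_1\omega^dnr^dK\le(16C_1\omega^d)^{11k}\,n^{-7/10}.
$$
If $c_0$ is small enough, the hypothesis on $k$ makes the first factor at most $n^{1/2}$, and also $n^{-1/5}\le1/4$. This proves \eqref{goal}.
\end{proof}

We can now show that Pareto optima keep their distance from their rivals. Call $x\in P(T)$ \emph{$\delta$-crowded} if it has a rival $y\in T$ with $\|V(y)-V(x)\|_\infty\le\delta$.

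\begin{prop}\label{separation}
There is $\eps=\eps(d)>0$ such that, for $\delta=\eps\kappa/n$ and every $T\subseteq S$, the expected number of $\delta$-crowded elements of $P(T)$ is at most $N/2$.
\end{prop}
\begin{proof}
Let $k_0=\lfloor c_0\log n/\log(2\omega)\rfloor$, so that $k_0+1\ge c_0\kappa$. We take $\eps\le\gamma\ln2$. Since $\kappa\le\log n$ and $kn^{\gamma/k}\ge\gamma\ln n$, we have $\delta\le1$ and $\delta\le r_k$ for all $k\ge1$. For each crowded $x$ choose a rival $x^A\in T$ with $\|V_x(A)\|_\infty\le\delta$. We classify $x$ by the size of $A$.

Assume first that $|A|>k_0$. For each $i$ let
$$Y_i=\{V_x(A'\setminus\{i\}):\ i\in A',\ x^{A'}\in T\text{ is a rival of }x\}.$$
This set does not depend on $v_i$. If $i\in A$, then $0<h_{Y_i}(-\tilde v_i)\le\delta$: the first inequality holds because $x\in P(T)$, and the second is witnessed by $A$. So at least $k_0+1$ of these $n$ events occur. By Lemmas \ref{layer} and \ref{redraw}, the expected number of such $x$, divided by $N$, is at most
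$$\frac{2nd\delta}{k_0+1}\le\frac{2d\eps}{c_0}.$$

If $k_0=0$ there is no other case. Otherwise $\kappa=\log n/\log(2\omega)$, and each remaining $A$ satisfies $k/2<|A|\le k$ for one of the positive values $k=\lfloor2^{-j}k_0\rfloor$, $j\ge0$. Fix such a $k$, and let
$$\A_{x,i}=\{A'\setminus\{i\}:\ i\in A',\ |A'|\le k,\ x^{A'}\in T\text{ is a rival of }x\}.$$
If $i\in A$, then $A\setminus\{i\}$ is $r_k$-exposed in $\A_{x,i}$. Otherwise some rival $x^{A'}\in T$ would satisfy $V_x(A')\preceq V_x(A)-r_k\one\preceq0$, contradicting $x\in P(T)$.

Let $U_i$ be the number of $r_k$-exposed members $B$ of $\A_{x,i}$ with $\|V_x(B)+\tilde v_i\|_\infty\le\delta$. We have just seen that $\sum_iU_i>k/2$ for the $x$ under consideration. As $v_i$ varies in a cell $w$, only sets $B$ with value in a fixed cube of side $3$ can contribute to $U_i$, and each does so on a set of volume at most $(2\delta)^d$. Hence $\int_wU_i\,dv_i$ is at most $(2\delta)^d$ times a sum of $3^d$ counts of $k$-probes. By Lemma \ref{redraw} and Proposition \ref{sparse}, the expected number of these $x$, divided by $N$, is at most
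$$
\frac{2n}k\cdot C\omega^d\delta^dr_k^{-(d-1)}\le C\omega^d\Big(\frac{\eps\kappa}k\Big)^dn^{-\gamma/k}.
$$
Put $u=\kappa/k$. Then $n^{-\gamma/k}=(2\omega)^{-\gamma u}$ and $\gamma u\ge\gamma/c_0\ge d$. So the last bound is at most $C\eps^du^d2^{-\gamma u}$. Since $u$ at least doubles from one value of $k$ to the next, these bounds add up to at most $C\eps^d$.

It remains to choose $\eps$ so that $2d\eps/c_0+C\eps^d\le1/2$.
\end{proof}

\begin{theorem}\label{upper}
Let $d\ge2$. Every $\phi$-smooth instance with $d$ perturbed objectives satisfies
$$
\E|P(S)|\le C\Big(\frac{n^2\phi}\kappa\Big)^d,\qquad\kappa=\max\left\{1,\frac{\log n}{\log(2\omega)}\right\}.
$$
For pure instances the exponent $d$ can be replaced by $d-1$. In particular, quasiconcave instances satisfy $\E|P(S)|\le C(n^2\phi/\log n)^d$.
\end{theorem}
\begin{proof}
Take $T$ with $\E|P(T)|=N$, and $\delta$ as in Proposition \ref{separation}. On average, at least $N/2$ elements of $P(T)$ are not crowded. Of any two distinct solutions, one is a rival of the other. So a cube of side $\delta$ contains the value of at most one uncrowded element.

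The set $V(T)$ lies in a cube of side $n\phi$. Hence $N\le2(n\phi/\delta+1)^d$. In a pure instance the values of the Pareto optima are $\delta$-exposed in $V(T)$, and Lemma \ref{packing} gives $N\le4d(n\phi/\delta+1)^{d-1}$. Finally, $n\phi/\delta=n^2\phi/(\eps\kappa)\ge1$ and $\E|P(S)|\le N$. The last statement follows from Remark \ref{omega}.
\end{proof}

\section{Lower bounds for the number of Pareto optima}\label{Lower}

We now check that Theorem \ref{upper} cannot be improved for quasiconcave instances. We return to the original scale. Here $d\ge1$, and we consider pure instances with $D=d+1$ perturbed objectives. The leaves are parameterized by the $d$-dimensional space $\Pi=\{b\in\R^D:\sum_jb_j=0\}$. We denote the orthogonal projection onto $\Pi$ by $\pi$, and the Euclidean norm by $|\cdot|$.

We shall use the following result of Bobkov and Chistyakov \cite{BC14}. A sum of $t$ independent random vectors of $\R^d$, each with density at most $\mu$, has density at most $C\mu t^{-d/2}$.

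\begin{prop}\label{cube}
If $S=\{0,1\}^n$ and the columns are uniform in $[-1,1]^D$, then $\E|P(S)|\ge c(n^2/\log n)^d$ for large $n$.
\end{prop}
\begin{proof}
Write $\ell=\log n$ and $U=\{u\in\R^D:\sum_ju_j=1,\ u_j\ge1/(2D)\text{ for all }j\}$. For $u\in U$, let $x(u)$ minimize $u\cdot V$, and put $b(u)=\pi V(x(u))$. We shall find many Pareto optima on leaves near $b(u)$, and then let $u$ vary. All estimates are uniform in $u$.

Fix $u$ and set $x=x(u)$. Put $z_i=(1-2x_i)v_i$, $a_i=u\cdot z_i=|u\cdot v_i|$ and $\xi_i=\pi z_i$. The $z_i$ are independent and uniform in a half of the cube. Given $a_i=a$, the vector $\xi_i$ is uniform in
$$Q_a=\{\xi\in\Pi:\|\xi-(u\cdot\xi)\one+a\one\|_\infty\le1\}.$$
We always have $|\xi_i|\le\sqrt D$. For $a\le1/2$, the set $Q_a$ contains the ball of radius $1/4$ about $0$, and $(1-a)Q_0\subseteq Q_a\subseteq(1+a)Q_0$, with $Q_0=-Q_0$. So for such $a$ the conditional law of $\xi_i$ has density at most $C$ and mean of norm at most $Ca$. The density of $a_i$ is at most $C$ everywhere, and at least $c$ on $[0,1/2]$.

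\medskip\noindent\emph{Step 1: the lightest sets.}
Call $a(A)=\sum_{i\in A}a_i$ the \emph{weight} of $A$. Let $R=\lceil\eta(n/\sqrt\ell)^d\rceil$, with $\eta\in(0,1)$ to be fixed. Let $\A$ be the family of the $R$ lightest sets, and $g$ their largest weight. This family is closed under taking subsets, so its members have size at most $\log R\le d\ell$.

Choose $\tau=C\ell/n$ so that, with probability $1-o(1)$, at least $3d\ell$ indices satisfy $a_i\le\tau$. Assume that this happens. Considering the subsets of $\lceil d\ell\rceil$ such indices, we get $g\le G:=\lceil d\ell\rceil\tau=O(\ell^2/n)$.

Let $\rho(t)$ be the number of sets of weight at most $t$, and suppose that $t+\tau\le g$. Each such set can be enlarged in at least $2d\ell$ ways by an index with $a_i\le\tau$. Each resulting set lies in $\A$, and so it arises at most $d\ell$ times. Hence $\rho(t+\tau)\ge2\rho(t)$. It follows that $\rho(g-j\tau)\le2^{-j}R$ for $j\ge0$, and
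\begin{equation}\label{weights}
\sum_{B\in\A}(g-a(B))^d\le C\tau^dR.
\end{equation}

Unconditionally, the expected number of sets of size $j\ge1$ and weight at most $G$ is at most $(CnG)^j/(j!)^2\le(C\ell/j)^{2j}$. For a small constant $\theta>0$, independent of $\eta$, the sum over $j\le\theta\ell$ is at most $n^{1/10}$. So with probability $1-o(1)$ the family $\A$ has at most $n^{1/8}$ members of size at most $\theta\ell$. Then each $A\in\A$ has at most $n^{1/4}$ sets $B\in\A$ with $|A\triangle B|\le\theta\ell$, because $A\setminus B$ and $B\setminus A$ are such members.

\medskip\noindent\emph{Step 2: many of them give Pareto optima.}
Condition on values of $a_1,\dots,a_n$ with the above properties, and let $A\in\A$. Suppose that $\Delta=V(x^A)-V(x^B)\succeq0$ for some $B\ne A$. Then $a(A)-a(B)=u\cdot\Delta\ge|\Delta|/(2D)$. Hence $B\in\A$ and $|\pi\Delta|\le2D(g-a(B))$.

For fixed $B$, the vector $\pi\Delta$ is a signed sum of $|A\triangle B|$ of the $\xi_i$. By the density bound quoted above and by \eqref{weights},
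$$
\Pr(x^A\notin P(S))\le C(\theta\ell)^{-d/2}\tau^dR+Cn^{1/4}G^d\le C\eta+o(1).
$$
We fix $\eta$ so that this is at most $1/8$. Moreover, $\pi V(x^A)-b(u)=\sum_{i\in A}\xi_i$ has second moment at most $C\ell$. So, for a constant $\Gamma$, its norm exceeds $\Gamma\sqrt\ell$ with probability at most $1/8$.

Call $u$ \emph{rich} if at least $R/2$ Pareto optima $y$ satisfy $|\pi V(y)-b(u)|\le\Gamma\sqrt\ell$. By Markov's inequality, $u$ is rich with probability at least $1/2-o(1)$.

\medskip\noindent\emph{Step 3: varying $u$.}
Let $\sigma=\Lambda\sqrt\ell/n$, with $\Lambda$ a large constant. Fix a set $U'\subseteq U$ of at least $c\sigma^{-d}$ points with mutual distances at least $\sigma$. Call $u\in U'$ \emph{isolated} if $|b(u')-b(u)|>2\Gamma\sqrt\ell$ for every other $u'\in U'$. We claim that this has probability $1-o(1)$.

Write $u'=u+te$, with $e\in\Pi$ a unit vector and $t\ge\sigma$. Almost surely $x(u')$ differs from $x(u)$ exactly on $A'=\{i:a_i+te\cdot\xi_i<0\}$. Thus $b(u')-b(u)=\sum_{i\in A'}\xi_i$, and each term has negative product with $e$.

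Let $\zeta=1/(16\sqrt d)$. Consider the $2d$ balls of $\Pi$ of radius $\zeta$ centred at $\pm f/8$, where $f$ runs over an orthonormal basis. With probability $1-o(1)$, each ball contains $\xi_i$ for at least $cn\sigma$ indices with $a_i<\zeta\sigma$, since these numbers are binomial with mean of order $n\sigma\to\infty$. Whatever $e$ is, we have $e\cdot\xi\le-\zeta$ on one of the balls, and the corresponding indices belong to $A'$. Hence $|b(u')-b(u)|\ge c\zeta\Lambda\sqrt\ell$. This proves the claim for large $\Lambda$.

Different rich and isolated points of $U'$ give disjoint sets of Pareto optima. Therefore
$$\E|P(S)|\ge(1/2-o(1))\,|U'|\,R/2\ge c(n/\sqrt\ell)^{2d}.\qedhere$$
\end{proof}

\begin{theorem}\label{lower}
Let $d\ge1$, let $n$ be large, and let $1\le\phi\le2^{n/(4d)}$. There is a pure $\phi$-smooth instance with $d+1$ perturbed objectives and uniform densities such that
$$\E|P(S)|\ge c\Big(\frac{n^2\phi}{\log n}\Big)^d.$$
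The same bound is attained by an instance with $d$ perturbed objectives, uniform densities and a suitable $V^0$.
\end{theorem}
\begin{proof}
Every entry will be uniform in an interval of length $2/\phi$. We take $\lfloor n/2\rfloor$ free variables with columns of mean $0$. They form a rescaled copy of the instance in Proposition \ref{cube}.

Let $s=2n/\phi$ and $J=\max\{0,\lfloor\log(\phi/16d)\rfloor\}$. For $l=1,\dots,d$ and $j=0,\dots,J-1$ we add a group of $\lceil2^{j+1}s\rceil$ variables, which $S$ forces to be equal. Their columns have equal means, with sum $2^js(e_l-e_D)$. If there is any group, then $\phi\ge2$ and the entries of these means have absolute value at most $1/2$, so the columns lie in $[-1,1]^D$. The groups use at most $d(2^{J+1}s+J)\le n/2$ variables. Any remaining variable is forced to be $0$.

The groups encode integers $t_1,\dots,t_d\in[0,2^J)$, and the mean of $V(x)$ is $s(t_1,\dots,t_d,-\sum_lt_l)$. If two solutions encode different integers, each has a coordinate in which its mean exceeds that of the other by at least $s$. The deviations from the means change this difference by at most $n/\phi<s$, so neither solution dominates the other. Thus $P(S)$ consists of $2^{Jd}\ge(\phi/32d)^d$ copies of the Pareto set of the free variables, and Proposition \ref{cube} applies.

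For the last statement, condition on the last objective. Fix an outcome for which the conditional expectation of $|P(S)|$ is at least the unconditional one, and take that objective as $V^0$.
\end{proof}

Theorems \ref{upper} and \ref{lower}, together with Remark \ref{omega}, give the following result.

\begin{cor}\label{order}
Fix $d$, and let $1\le\phi\le2^{n/(4d)}$. The largest expected number of Pareto optima is
$$\Theta\left(\Big(\frac{n^2\phi}{\log n}\Big)^d\right)$$
in each of the following classes:
\begin{enumerate}
\item quasiconcave $\phi$-smooth instances with $d\ge2$ perturbed objectives and one arbitrary objective;
\item quasiconcave pure $\phi$-smooth instances with $d+1\ge2$ perturbed objectives.
\end{enumerate}
For fixed $\phi$, the order is $n^{2d}/\log^dn$ in both classes even if quasiconcavity is dropped.
\end{cor}

\begin{remark}
Some restriction on $\phi$ is needed in the lower bound, since $|P(S)|\le2^n$. The upper bound holds for every $\phi$.
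\end{remark}

\section{An example}\label{Example}

Following \cite{BV04}, let $d=1$, $S=\{0,1\}^n$ and $V^0(x)=-\sum_i2^{-i}x_i$, with the $v_i$ uniform in $[0,1]$. We add the variables one at a time. Before step $i$, the values of the Pareto optima cut $[0,v_1+\dots+v_{i-1}]$ into gaps of length at most $1$. All these optima survive with $x_i=0$. Setting $x_i=1$ in one of them gives a new optimum exactly when $v_i$ is shorter than the gap to its right, or when it is the last one. So step $i$ adds $1+(i-1)/2$ optima on average, and
$$\E|P(S)|=\frac{n(n-1)}4+n+1.$$
Hence Theorem \ref{upper} fails for $d=1$.

Now take $d$ independent copies of this instance on disjoint blocks of $\lfloor n/d\rfloor$ variables. Let the $j$-th perturbed objective involve only the $j$-th block, and let $V^0$ be the sum over the blocks. Every $d$-tuple of Pareto optima of the blocks is Pareto optimal, so the expected number is at least $cn^{2d}$.

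This instance is not smooth, because many coefficients are exactly $0$. It belongs to the \emph{zero-preserving} model of \cite{BR15}. By Theorem \ref{upper}, for $d\ge2$ and fixed $\phi$ that model allows more Pareto optima than the standard one, by a factor of at least $c\log^dn$. In our proof the difference lies in \eqref{cheap}, where one column must fall into a small cube in at least two coordinates at once.

\section{Links between Pareto sets and the knapsack problem}\label{Links}

The algorithm of Nemhauser and Ullmann \cite{NU69} solves the knapsack problem by computing, for each $i$, the Pareto set $P_i$ of the first $i$ items with respect to weight and profit. It runs in time $O(\sum_i|P_i|)$ (cf. \cite{BV04,Ro20}). The result of \cite{BRV07} bounds the expectation of this time by $O(n^3\phi)$, and it allows one of the two objectives to be arbitrary. When both are perturbed, we can do better.

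\begin{cor}\label{knapsack}
Suppose that all weights and profits are independent, with quasiconcave densities on $[0,1]$ bounded by $\phi$. Then the Nemhauser--Ullmann algorithm runs in expected time $O(n^3\phi/\log n)$.
\end{cor}
\begin{proof}
After a change of sign in the profits, the first $i$ items form a pure instance with two perturbed objectives. Theorem \ref{upper} gives $\E|P_i|\le Ci^2\phi/\log i$ for $i\ge2$, and we sum over $i$.
\end{proof}

\section{Conclusions and future work}\label{Conclusions}

We have shown that, once two objectives are perturbed, Pareto optima typically lie at distance at least $c\log n/(n\phi)$ from all their rivals, whatever the feasible set. For quasiconcave densities this gives the smoothed number of Pareto optima up to a factor that depends only on $d$. Two questions are not answered here.
\begin{itemize}
\item \textbf{Densities with many peaks.} For arbitrary densities and unbounded $\phi$, our upper and lower bounds differ by a factor of order $\min\{\log(2\phi),\log n\}^d$. We do not know whether the dependence on $\omega$ in Theorem \ref{upper} is necessary.
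\item \textbf{Integer variables.} We have treated only binary variables. For $S\subseteq\{0,\dots,K\}^n$, it would be interesting to know how the logarithmic gain depends on $K$.
\end{itemize}

\end{document}
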